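\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conventions}[thm]{Conventions}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{$\A^1$-connectedness and separable rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth proper variety is separably rationally connected if and only if $R$-equivalence on it is trivial over every separably closed field. Hence $\A^1$-connected smooth proper varieties are separably rationally connected in every characteristic. It follows that a smooth specialization of a retract rational variety is separably rationally connected, and that a geometrically retract rational variety with good reduction over a $p$-adic field has no nonzero zero-cycle classes of degree zero.
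\end{abstract}

\maketitle

\section{Introduction}
\label{section-intro}

A basic theorem of Koll\'ar, Miyaoka and Mori \cite{KMM} says that a smooth proper variety in characteristic $0$ whose points can be joined by chains of rational curves carries a very free rational curve. This is false in characteristic $p$, where the varieties with a very free curve form the smaller class of \emph{separably rationally connected} varieties. Chains of rational curves also govern \emph{$\A^1$-connectedness}: by a theorem of Asok and Morel \cite{Asok-Morel}, the $\A^1$-connected components of a proper variety over a field are its $R$-equivalence classes.

Asok and Morel showed that a separably rationally connected smooth proper variety over a perfect field is \emph{weakly $\A^1$-connected}, that is, it has a single $\A^1$-connected component over each separably closed field. They obtained the converse in characteristic $0$ (see \cite[\S\S 2.3--2.4]{Asok-Morel}). In positive characteristic, to our knowledge, it has remained open even whether an $\A^1$-connected smooth proper variety is separably rationally connected. We settle both points.

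\begin{mainthm}
Let $X$ be a smooth, proper, geometrically connected variety over a field $k$ with algebraic closure $\bar k$. The following are equivalent:
\begin{itemize}
\item[(1)] $X$ is separably rationally connected.
\item[(2)] $X(K)/R$ is a singleton for every separably closed field $K \supset k$.
\item[(3)] Over some separable extension of $\bar k(X)$, the generic point of $X_{\bar k}$ is $R$-equivalent to a point of $X(\bar k)$.
\end{itemize}
In particular, if $X$ is $\A^1$-connected, then it is separably rationally connected.
\end{mainthm}

The new implication is $(3) \Rightarrow (1)$. It is a special case of Theorem \ref{theorem formula}, which reads off from the $R$-equivalence class of the generic point the least number $c(X)$ of trivial summands of the tangent bundle along a free rational curve. We deduce that $c(X)$ is an $\A^1$-homotopy invariant (Corollary \ref{corollary invariance}).

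The closest earlier results concern differential forms. Colliot-Th\'el\`ene \cite[Proposition 3.30]{CT} proved that the positive tensor powers of the sheaves $\Omega^i_X$, $i \geq 1$, have no global sections if $R$-equivalence on $X$ is trivial over all fields. Fiammengo and L\"uders \cite[Proposition 3.2]{Fiammengo-Luders} recently proved the same vanishing in characteristic $p$ when (3) holds over an extension of degree prime to $p$. A very free curve forces this vanishing, so the Main Theorem strengthens both results.

Separable rational connectedness is not preserved by smooth specialization; the variety used in \cite[\S 1.2]{Fiammengo-Luders} is an example. The Main Theorem implies that the special fibre is nevertheless separably rationally connected when the geometric generic fibre is retract rational, or has a unirational parametrization of degree prime to $p$ (Corollary \ref{corollary specialization}). For such varieties, this removes the hypothesis on the special fibre from the theorems of Koll\'ar--Szab\'o and Koll\'ar on zero-cycles and $R$-equivalence over local fields (Corollary \ref{corollary p-adic}).

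Our proof shortens a chain one link at a time by smoothing combs, as in \cite{KMM}. The usual dimension count produces a smoothing over a base that may be inseparable, and this is where the argument breaks in characteristic $p$. We use the derivations of the field of definition of the chain to control the obstruction space. What is left of it can be killed by the tangent directions of the teeth, a device due to Graber, Harris and Starr \cite{GHS}.

The paper is arranged as follows. Section \ref{section-preliminaries} collects the known facts on $R$-equivalence and free curves that we need. In Section \ref{section-combs}, we study derivations along a rational curve and prove a smoothing lemma. The Main Theorem and its consequences are proved in Section \ref{section-proofs}.

\section{Preliminaries on \texorpdfstring{$R$}{R}-equivalence and free curves}
\label{section-preliminaries}

Let $X$ be a proper scheme over a field $k$ and let $K/k$ be a field extension. \emph{$R$-equivalence} is the equivalence relation on $X(K)$ generated by $f(0) \sim f(\infty)$, where $f$ runs over the $k$-morphisms $\P^1_K \to X$. We write $X(K)/R$ for the quotient.

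We denote by $\pi_0^{\A^1}(X)$ the Nisnevich sheaf of $\A^1$-connected components of $X$. The map $X \to \pi_0^{\A^1}(X)$ is an epimorphism \cite[\S 2, Corollary 3.22]{Morel-Voevodsky}, and $X$ is called \emph{$\A^1$-connected} if its target is the one-point sheaf.

\begin{thm}[{\cite[Theorem 2.4.3]{Asok-Morel}}]
\label{theorem Asok-Morel}
If $X$ is proper over $k$ and $K/k$ is finitely generated and separable, then $X(K) \to \pi_0^{\A^1}(X)(K)$ induces a bijection $X(K)/R \simeq \pi_0^{\A^1}(X)(K)$.
\end{thm}

We also need the specialization of $R$-equivalence, due to Madore and Koll\'ar; see \cite{Kollar-specialization} or \cite[Lemma 2.8]{Fiammengo-Luders}.

\begin{lem}
\label{lemma specialization}
Let $\sX$ be a proper scheme over a discrete valuation ring with fraction field $F$ and residue field $\kappa$. Then $R$-equivalent points of $\sX(F)$ reduce to $R$-equivalent points of $\sX(\kappa)$.
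\end{lem}

For the rest of this section and in Section \ref{section-combs}, the field $k$ is algebraically closed and $X$ is a smooth, proper, connected $k$-variety of dimension $n$. All fields contain $k$.

\begin{defn}
Let $g: \P^1_K \to X$ be a morphism, possibly constant, and write $g^*T_X \simeq \bigoplus_{i=1}^n \sO(a_i)$. We say that $g$ is \emph{free} if all $a_i \geq 0$, and \emph{very free} if all $a_i \geq 1$. The sum of the summands with $a_i \geq 1$ is a canonical subbundle, denoted by $(g^*T_X)^+$. We define $c(X)$ to be the least corank of $(g^*T_X)^+$ as $g$ runs over the free morphisms $\P^1_k \to X$.
\end{defn}

The number $n - c(X)$ is the \emph{positive rank} studied by Shen \cite{Shen}. Allowing free morphisms over extensions $K/k$ does not change $c(X)$. Indeed, such a morphism and a splitting of $g^*T_X$ are defined over a finitely generated $k$-algebra, and can be specialized at a $k$-point.

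\begin{thm}[{\cite[IV.3.7, IV.3.9]{Kollar-book}}]
\label{theorem very free}
The variety $X$ is separably rationally connected if and only if $c(X) = 0$. In that case, any two points of $X(k)$ lie on a very free curve.
\end{thm}

We write $g'(0)$ for the tangent vector of $g$ at $0$, taken with respect to the standard coordinate. Similarly, a section $\sigma \in H^0(g^*T_X(-0))$ has a derivative $\sigma'(0)$. The splitting of $g^*T_X$ shows that these derivatives fill up the fibre $(g^*T_X)^+_0$.

\begin{lem}
\label{lemma deformation}
Let $g: \P^1_K \to X$ be free, let $A = K[[s_1, \ldots, s_m]]$ and let $y \in X(A)$ reduce to $g(0)$. Then $g$ lifts to a morphism $\tilde g: \P^1_A \to X$ with $\tilde g(0) = y$. If $A = K[[s]]$, the point $y$ is constant and $\sigma \in H^0(g^*T_X(-0))$, then we can arrange that
\[
\tilde g'(0) \equiv g'(0) + s\, \sigma'(0) \pmod{s^2}.
\]
\end{lem}

\begin{proof}
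The first-order deformations of $g$ fixing $g(0)$ are the elements of $H^0(g^*T_X(-0))$. The obstructions to lifting with a prescribed value at $0$ lie in $H^1(g^*T_X(-0))$, which vanishes since $g$ is free. We thus obtain a formal lifting with the required properties. It is algebraic by Grothendieck's existence theorem \cite[5.4.1]{EGA}.
\end{proof}

\section{Derivations and smoothing of combs}
\label{section-combs}

\begin{defn}
Let $x \in X(K)$ and put $T_x = x^*T_X$. For $\delta \in \Der_k(K)$, let $\delta(x) \in T_x$ be the composite
\[
x^*\Omega_{X/k} \to \Omega_{K/k} \xrightarrow{\delta} K.
\]
These vectors form a $K$-subspace $D_x \subset T_x$. The \emph{rank} of $x$ is $\rk(x) = \dim_K D_x$, which is also the rank of $x^*\Omega_{X/k} \to \Omega_{K/k}$.
\end{defn}

The rank cannot increase when $K$ is replaced by an extension $K'$. It is unchanged if $K'/K$ is separable, because $\Omega_{K/k} \otimes_K K' \to \Omega_{K'/k}$ is then injective. In particular, the generic point of $X$ has rank $n$ over every separable extension of $k(X)$. Since $k$ is perfect, a point defined over a finitely generated subfield of transcendence degree $d$ over $k$ has rank at most $d$.

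\begin{lem}
\label{lemma semicontinuity}
Let $A = K[[s_1, \ldots, s_m]]$ and let $x \in X(A)$. If the reduction $x_0 \in X(K)$ has rank $n$, then $x$ has rank $n$ over $\Frac A$.
\end{lem}

\begin{proof}
Let $\delta \in \Der_k(K)$ act on $A$ coefficientwise. This gives a $k$-derivation of $A$, and hence an element $\delta(x)$ of the free $A$-module $x^*T_X$ which reduces to $\delta(x_0)$. By Nakayama's lemma, these elements generate $x^*T_X$.
\end{proof}

The next lemma rests on the same splitting of $\Omega_{\P^1_K/k}$ as the vanishing results of \cite{CT} and \cite{Fiammengo-Luders}.

\begin{lem}
\label{lemma derivations}
Let $g: \P^1_K \to X$ be a morphism and put $E = g^*T_X$.
\begin{itemize}
\item[(a)] For every $a \in \P^1(K)$, each vector of $D_{g(a)}$ is the value at $a$ of a global section of $E$.
\item[(b)] If $g(\infty)$ has rank $n$, then $g$ is free and $D_{g(0)} + E^+_0 = T_{g(0)}$. In particular, $\rk(g(0)) \geq c(X)$.
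\end{itemize}
\end{lem}

\begin{proof}
Since $\P^1_K = \P^1_k \times_k \Spec K$, we have
\[
\Omega_{\P^1_K/k} = (\Omega_{K/k} \otimes_K \sO) \oplus \Omega_{\P^1_K/K}.
\]
For $\delta \in \Der_k(K)$, let $\delta(g) \in H^0(E)$ be the composite
\[
g^*\Omega_{X/k} \to \Omega_{\P^1_K/k} \to \Omega_{K/k} \otimes_K \sO \xrightarrow{\delta} \sO.
\]
If $a \in \P^1(k)$, then the pullback of absolute differentials along $a: \Spec K \to \P^1_K$ is the identity on the first summand and zero on the second. So the value of $\delta(g)$ at $a$ is $\delta(g(a))$. This proves (a) for $a = 0$. The general case follows on composing $g$ with a $K$-automorphism of $\P^1_K$ that takes $0$ to $a$.

Suppose that $g(\infty)$ has rank $n$. Then the sections $\delta(g)$ span the fibre of $E$ at $\infty$, so $E$ has no summand of negative degree. Hence $g$ is free and $E/E^+$ is a trivial bundle. The images of the $\delta(g)$ span its fibre at $\infty$, and therefore also its fibre at $0$. This proves (b).
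\end{proof}

We now come to the smoothing lemma, a variant of the comb construction of \cite{GHS}. We give a full proof, since we need the smoothing to exist over $K[[s]]$ itself and we do not assume that the curves are immersed. Let $t$ be the coordinate on $\P^1_K$ and put $\omega = \Omega_{\P^1_K/K}$. We trivialize $\omega(\infty) \simeq \sO(-1)$ over $\A^1_K$ by $dt$.

\begin{lem}
\label{key-lemma}
Let $f: \P^1_K \to X$ be a morphism and put $E = f^*T_X$. Suppose that we are given distinct elements $t_1 = 0, t_2, \ldots, t_m$ of $K$ and morphisms $g_1, \ldots, g_m: \P^1_K \to X$ with the following properties:
\begin{itemize}
\item Each $g_i$ is free and $g_i(0) = f(t_i)$. We put $v_i = g_i'(0) \in E_{t_i}$.
\item If $\alpha \in H^0(E^\vee \otimes \omega(\infty))$ satisfies $\langle \alpha(t_i), v_i \rangle = 0$ for $2 \leq i \leq m$, then $\alpha = 0$.
\end{itemize}
Then there is a morphism $h: \P^1_{K((s))} \to X$ such that $h(\infty) = f(\infty)$ and such that $h(0)$ comes from a point of $X(K[[s]])$ with reduction $g_1(\infty)$.
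\end{lem}

\begin{proof}
Let $A$ be $K[[s]]$ or one of its quotients $A_N = K[[s]]/(s^N)$. For $q = (q_1, \ldots, q_m) \in (sA)^m$, define $C_q \subset (\P^1 \times (\P^1)^m)_A$ by the bihomogeneous forms of the equations
\[
(t - t_i)\, u_i = q_i, \qquad 1 \leq i \leq m,
\]
where $t, u_1, \ldots, u_m$ are the coordinates on the factors. Away from $t = t_i$, the $i$-th equation simply determines $u_i$. So $C_q$ is a flat projective curve over $A$. Its closed fibre $C$ consists of the \emph{handle} $\{u_1 = \cdots = u_m = 0\}$, with coordinate $t$, and $m$ \emph{teeth}. The $i$-th tooth has coordinate $u_i$ and meets the handle in a node at $t = t_i$, $u_i = 0$. The curve $C_q$ has two sections
\[
z = \{t = \infty\} \quad \text{and} \quad w = \{t = 0,\ u_1 = \infty\}.
\]
The morphisms $f$ and $g_i$ glue to a morphism $F_1: C \to X$.

Since $H^1(g_i^*T_X(-0)) = 0$ for all $i$, restriction to the handle is an isomorphism
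\[
H^1(C, F_1^*T_X(-z)) \xrightarrow{\simeq} H^1(\P^1_K, E(-\infty)) =: H.
\]
Let $\theta_i \in H$ be the class of the principal part $v_i/(t - t_i)$ at $t_i$. By Serre duality, the dual of $H$ is $H^0(E^\vee \otimes \omega(\infty))$, and a section $\alpha$ pairs with $\theta_i$ to give $\langle \alpha(t_i), v_i \rangle$. So our hypothesis says that $\theta_2, \ldots, \theta_m$ span $H$.

We construct, by induction on $N$, compatible tuples $q \in (sA_N)^m$ with $q_1 = s$ and morphisms $F_N: C_q \to X$ that lift $F_1$ and are constant along $z$. Suppose that this has been done for some $N \geq 1$. Choose a lift $q' \in (sA_{N+1})^m$ of $q$ with $q_1' = s$. As $X$ is smooth, $F_N$ lifts on the members of an affine open cover of $C_{q'}$, with constant value along $z$. The differences of these local lifts form a \v{C}ech cocycle. Its class $o(q') \in H$ vanishes if and only if there is a global lift that is constant along $z$.

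Fix $i$ and $\lambda \in K$, and let $q''$ be obtained from $q'$ by adding $\lambda s^N$ to $q'_i$. We claim that, up to a sign depending only on conventions,
\begin{equation}
\label{equation obstruction}
o(q'') - o(q') = \pm \lambda\, \theta_i.
\end{equation}
Away from the $i$-th node, the curves $C_{q'}$ and $C_{q''}$ are isomorphic as liftings of $C_q$. On the rest of the $i$-th tooth we identify them by the coordinate $u_i$, and off this tooth we identify them by forgetting $u_i$. Choose the cover so that the $i$-th node lies in just one small member $W$, and use the same local lifts for $q'$ and $q''$ on all the other members.

Choose \'etale coordinates on $X$ near $f(t_i)$. On $W$, the local lift for $q'$ is given by an $n$-tuple $\Phi(t, u_i)$ of functions that are regular near $(t_i, 0)$ in $\A^2_{A_{N+1}}$. The same tuple defines a local lift for $q''$. Along the handle, $u_i$ equals $q_i'/(t - t_i)$ on the first curve and $(q_i' + \lambda s^N)/(t - t_i)$ on the second. So, along the handle, the two lifts differ by $s^N$ times
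\[
\frac{\lambda}{t - t_i} \cdot \frac{\partial \Phi_0}{\partial u_i}(t, 0), \qquad \text{where } \Phi_0 = \Phi \bmod s.
\]
Since $\Phi_0(t_i, u_i)$ represents $g_i$, this expression has principal part $\lambda v_i/(t - t_i)$. This proves \eqref{equation obstruction}.

As $\theta_2, \ldots, \theta_m$ span $H$, we can adjust $q_2', \ldots, q_m'$ so that the obstruction vanishes. This gives $F_{N+1}$ and completes the induction.

By \cite[5.4.1]{EGA}, we obtain $q \in (sK[[s]])^m$ with $q_1 = s$ and a morphism $F: C_q \to X$ that lifts $F_1$ and is constant along $z$. The formulas $u_i = q_i/(t - t_i)$ define a morphism from $\P^1_{K((s))}$ to the generic fibre of $C_q$. It takes $\infty$ to $z$ and, because $q_1 \neq 0$, it takes $0$ to $w$. Its composite with $F$ is the required morphism $h$, since $F \circ w$ reduces to $g_1(\infty)$.
\end{proof}

\section{Proof of the main theorem}
\label{section-proofs}

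\begin{conventions}
\mbox{}
\begin{itemize}
\item[(1)] Unless stated otherwise, $k$ is algebraically closed and $X$ is a smooth, proper, connected $k$-variety of dimension $n$, with generic point $\eta_X \in X(k(X))$.
\item[(2)] We call $y \in X(K)$ \emph{accessible} if there are a field extension $K'/K$ and a morphism $g: \P^1_{K'} \to X$ such that $g(0) = y$ and $g(\infty)$ has rank $n$.
\end{itemize}
\end{conventions}

A point of rank $n$ is accessible, as one sees by taking $g$ constant. An accessible point has rank at least $c(X)$, by Lemma \ref{lemma derivations}(b). An accessible point remains accessible over any finitely generated separable extension $M/K$, because $M$ and $K'$ have a compositum that is separable over $K'$.

\begin{thm}
\label{theorem accessible}
Let $y, z \in X(K)$ be $R$-equivalent. If $y$ is accessible, then so is $z$.
\end{thm}

\begin{proof}
We may assume that $y = f(0)$ and $z = f(\infty)$ for a morphism $f: \P^1_K \to X$. It suffices to show that $z$ is accessible over some extension of $K$. So we may also assume that there is a morphism $g_1: \P^1_K \to X$ such that $g_1(0) = y$ and $g_1(\infty)$ has rank $n$. It is free, by Lemma \ref{lemma derivations}(b). Below we replace $K$ by $K((s))$ finitely many times. The point $g_1(\infty)$ keeps rank $n$ under such extensions, by Lemma \ref{lemma semicontinuity}.

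Put $E = f^*T_X$ and $t_1 = 0$. Suppose that for some $m \geq 1$ we have distinct $t_1, \ldots, t_m \in K$ and free curves $g_1, \ldots, g_m$ with $g_i(0) = f(t_i)$. Consider the finite-dimensional space
\[
V = \{ \alpha \in H^0(E^\vee \otimes \omega(\infty)) \mid \langle \alpha(t_i), g_i'(0) \rangle = 0 \text{ for } 2 \leq i \leq m \},
\]
whose formation commutes with field extensions. Suppose that $V$ contains a section $\alpha \neq 0$. We show that one more curve can be added so that $\dim V$ drops.

Let $L = K((s))$ and $t_{m+1} = s$. The point $f(s) \in X(K[[s]])$ reduces to $g_1(0)$. By Lemma \ref{lemma deformation}, we can deform $g_1$ to a morphism $g: \P^1_L \to X$ with $g(0) = f(s)$. The point $g(\infty)$ has rank $n$, by Lemma \ref{lemma semicontinuity}. So Lemma \ref{lemma derivations}(b), applied over $L$, shows that $g$ is free and that
\begin{equation}
\label{equation span}
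D_{f(s)} + (g^*T_X)^+_0 = T_{f(s)}.
\end{equation}

The linear form $\alpha(s)$ on $T_{f(s)}$ is nonzero, since $s$ is transcendental over $K$. It vanishes on $D_{f(s)}$. Indeed, by Lemma \ref{lemma derivations}(a), every vector of $D_{f(s)}$ is the value at $s$ of a global section $\tau$ of $E_L$, and
\[
\langle \alpha, \tau \rangle \in H^0(\P^1_L, \omega(\infty)) = 0.
\]
It now follows from \eqref{equation span} that $\alpha(s)$ does not vanish on $(g^*T_X)^+_0$. Hence there is a section $\sigma \in H^0(g^*T_X(-0))$ with $\langle \alpha(s), \sigma'(0) \rangle \neq 0$.

Apply Lemma \ref{lemma deformation} over $L[[r]]$, where $r$ is a new variable. We obtain a lift $g_{m+1}$ of $g$ with $g_{m+1}(0) = f(s)$ and
\[
\langle \alpha(s), g_{m+1}'(0) \rangle \equiv \langle \alpha(s), g'(0) \rangle + r \langle \alpha(s), \sigma'(0) \rangle \pmod{r^2}.
\]
The left side is therefore nonzero. The curve $g_{m+1}$ is free over $L((r))$, by Lemmas \ref{lemma semicontinuity} and \ref{lemma derivations}(b). Thus, replacing $K$ by $L((r))$ and adding $(t_{m+1}, g_{m+1})$ lowers $\dim V$.

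After finitely many steps we have $V = 0$, and Lemma \ref{key-lemma} applies. It gives a morphism $h$ over an extension of $K$ with $h(\infty) = z$. The point $h(0)$ has rank $n$, by Lemma \ref{lemma semicontinuity}. Interchanging $0$ and $\infty$, we see that $z$ is accessible.
\end{proof}

\begin{thm}
\label{theorem formula}
\mbox{}
\begin{itemize}
\item[(a)] If $K/k(X)$ is separable and $y \in X(K)$ is $R$-equivalent to $\eta_X$, then $\rk(y) \geq c(X)$.
\item[(b)] There is a finitely generated separable extension $K/k(X)$ over which $\eta_X$ is $R$-equivalent to a point $y \in S(K)$, where $S \subset X$ is a $k$-subvariety of dimension $c(X)$.
\end{itemize}
Thus $c(X)$ is the least rank of a point that is $R$-equivalent to $\eta_X$ over a separable extension of $k(X)$.
\end{thm}

\begin{proof}
\emph{Proof of} (a): The point $\eta_X$ has rank $n$ over $K$, so it is accessible. By Theorem \ref{theorem accessible}, the point $y$ is accessible. Hence $\rk(y) \geq c(X)$.

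\noindent \emph{Proof of} (b): Choose a free curve $g: \P^1_k \to X$ such that, for $E = g^*T_X$, the bundle $E/E^+$ has rank $c(X)$. Choose a smooth locally closed subvariety $S \subset X$ through $g(0)$ whose tangent space there is a complement to $E^+_0$.

The morphisms $\P^1 \to X$ form an algebraic space locally of finite type over $k$ \cite[\S 6]{Artin}. Evaluation at $0$ is smooth at $g$, since $H^1(E(-0)) = 0$. So the subspace $B$ of morphisms taking $0$ into $S$ is smooth at $g$, with tangent space
\[
\{ \sigma \in H^0(E) \mid \sigma(0) \text{ is tangent to } S \}.
\]
The values of these sections at $\infty$ include $E^+_\infty$, as one sees from the sections vanishing at $0$. They also map onto $(E/E^+)_\infty$, since $E$ is globally generated and $E/E^+$ is trivial. Hence evaluation at $\infty$ is a morphism $B \to X$ that is smooth at $g$.

Let $K$ be the function field of a small connected \'etale chart of $B$ at $g$. Evaluation at $\infty$ makes $K$ a separable extension of $k(X)$, and the universal curve joins $\eta_X$ to a point of $S(K)$.
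\end{proof}

\begin{proof}[Proof of the Main Theorem]
Here $k$ is an arbitrary field. Assume (1) and let $K \supset k$ be separably closed. The set $X(K)$ is nonempty, since $X$ is smooth. Let $x, y \in X(K)$ be distinct. The very free curves taking $0$ to $x$ and $\infty$ to $y$ form a smooth algebraic space over $K$. This space is nonempty by Theorem \ref{theorem very free}, so it has a $K$-point. This proves (2).

Condition (2) implies (3), on taking for $K$ a separable closure of $\bar k(X)$.

Assume (3). A point of $X(\bar k)$ has rank $0$ over every extension of $\bar k$, so Theorem \ref{theorem formula}(a) gives $c(X_{\bar k}) = 0$. Now (1) follows from Theorem \ref{theorem very free}.

Finally, suppose that $X$ is $\A^1$-connected. By Theorem \ref{theorem Asok-Morel}, it has a $k$-point, and this point is $R$-equivalent to the generic point over $k(X)$. Thus (3) holds.
\end{proof}

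\begin{rmk}
One cannot replace ``separably closed'' by ``algebraically closed'' in (2). For odd $p$, the Fermat surface of degree $p+1$ in characteristic $p$ is unirational \cite{Shioda}, so $R$-equivalence on it is trivial over every algebraically closed field. But it carries a nonzero $2$-form.
\end{rmk}

\begin{cor}
\label{corollary invariance}
Let $X$ and $Y$ be smooth, proper, connected varieties over an algebraically closed field $k$. If there is an epimorphism of sheaves $\phi: \pi_0^{\A^1}(Y) \to \pi_0^{\A^1}(X)$, then $c(X) \leq c(Y)$. In particular, $c(X) = c(Y)$ if $X$ and $Y$ are $\A^1$-weakly equivalent.
\end{cor}

\begin{proof}
The composite $Y \to \pi_0^{\A^1}(X)$ is an epimorphism, and it lifts to a morphism $\psi: Y' \to X$ on a Nisnevich cover $Y' \to Y$. So there is a point $y \in Y'(k(X))$ such that $\psi(y)$ and $\eta_X$ have the same image in $\pi_0^{\A^1}(X)(k(X))$. Replace $Y'$ by the connected component containing $y$. By Theorems \ref{theorem Asok-Morel} and \ref{theorem accessible}, the point $\psi(y)$ is accessible. Choose $g: \P^1_{K'} \to X$ such that $g(0) = \psi(y)$ and $g(\infty)$ has rank $n$.

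The completed local ring $A$ of $Y'_{K'}$ at $y$ is a power series ring over $K'$, and $\Frac A$ contains $k(Y')$. Apply Lemma \ref{lemma deformation} to $g$ and the point $\Spec A \to Y' \to X$. Together with Lemma \ref{lemma semicontinuity}, this shows that $\psi(\eta_{Y'}) \in X(k(Y'))$ is accessible.

By Theorem \ref{theorem formula}(b) for $Y$, there is a finitely generated separable extension $M/k(Y')$ over which $\eta_Y$ is $R$-equivalent to a point $y_0 \in Y(K_0)$, where $K_0 \subset M$ has transcendence degree at most $c(Y)$ over $k$. Choose $x_0 \in X(K_0)$ representing the image of $y_0$ under $\phi$. By Theorem \ref{theorem Asok-Morel}, the points $x_0$ and $\psi(\eta_{Y'})$ are $R$-equivalent over $M$. Hence $x_0$ is accessible over $M$, and $c(X) \leq \rk(x_0) \leq c(Y)$.
\end{proof}

We turn to specialization. Let $p$ be a prime and let $Y$ be a proper variety over an algebraically closed field $\bar F$. Consider the following condition:
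\begin{itemize}
\item[$(*)_p$] The generic point of $Y$ is $R$-equivalent to a point of $Y(\bar F)$ over a finite extension of $\bar F(Y)$ of degree prime to $p$.
\end{itemize}
This says that $p$ does not divide the \emph{index of $R$-triviality} of \cite[Definition 2.10]{Fiammengo-Luders}. It holds if $Y$ is $\A^1$-connected. It also holds if $Y$ is retract rational, or has a unirational parametrization of degree prime to $p$. In these two cases, over an extension of degree prime to $p$, the generic point lifts along a morphism $U \to Y$ with $U$ open in an affine space, and the lift can be joined to a point of $U(\bar F)$ by a line.

\begin{cor}
\label{corollary specialization}
Let $\sO$ be a discrete valuation ring with fraction field $F$ and with arbitrary residue field $k$ of characteristic $p > 0$. Let $\sX$ be a smooth proper $\sO$-scheme with geometrically connected fibres. If $\sX_{\bar F}$ satisfies $(*)_p$, then $X = \sX_k$ is separably rationally connected.
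\end{cor}

\begin{proof}
The data in $(*)_p$ are defined over a finite extension of $F$. By the Krull--Akizuki theorem, this extension is the fraction field of a discrete valuation ring dominating $\sO$. The conclusion is insensitive to extensions of $k$. So we may assume that there is an extension $L/F(\sX_F)$ of degree prime to $p$ over which the generic point of $\sX_F$ is $R$-equivalent to a point $y \in \sX(F) = \sX(\sO)$.

The local ring of $\sX$ at the generic point of $X$ is a discrete valuation ring with residue field $k(X)$. Let $M$ be the fraction field of its completion. Since $L/F(\sX_F)$ is separable, $L \otimes_{F(\sX_F)} M$ is a product of fields. One of them, say $L'$, has degree prime to $p$ over $M$. As $M$ is complete, the degree of the residue field $\kappa$ of $L'$ over $k(X)$ divides $[L':M]$. Hence $\kappa/k(X)$ is separable.

Apply Lemma \ref{lemma specialization} over the valuation ring of $L'$. It shows that the generic point of $X$ is $R$-equivalent over $\kappa$ to the reduction of $y$, which lies in $X(k)$. Passing to a compositum of $\kappa$ and $\bar k(X)$, we obtain condition (3) of the Main Theorem.
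\end{proof}

\begin{cor}
\label{corollary p-adic}
Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $k$. Let $Y$ be a geometrically connected $F$-variety having a smooth projective model over the ring of integers of $F$, with special fibre $X$. Suppose that $Y_{\bar F}$ is retract rational or, more generally, satisfies $(*)_p$. Then every zero-cycle of degree zero on $Y$ is rationally equivalent to zero, and the reduction map $Y(F)/R \to X(k)/R$ is bijective.
\end{cor}

\begin{proof}
For a smooth projective model whose special fibre is separably rationally connected, the first assertion is a theorem of Koll\'ar and Szab\'o \cite{Kollar-Szabo}, and the second is a theorem of Koll\'ar \cite{Kollar-specialization}. Corollary \ref{corollary specialization} supplies this hypothesis.
\end{proof}

\begin{rmk}
Asok and Morel ask whether every $\A^1$-connected smooth proper variety is retract rational \cite[Remark 2.3.11]{Asok-Morel}. We do not answer that question. The Main Theorem shows that a counterexample cannot be detected by the failure of separable rational connectedness.
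\end{rmk}

The curves constructed in Theorem \ref{theorem accessible} are defined over iterated Laurent series fields, so they do not yield a parametrization by an affine space. This leaves the following intermediate problem.

\begin{q}
Is every $\A^1$-connected smooth proper variety over an algebraically closed field separably unirational?
\end{q}

\end{document}
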